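\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\allowdisplaybreaks

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{N-1}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator*{\esup}{ess\,sup}
\DeclareMathOperator*{\einf}{ess\,inf}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Fractional $p$-Laplacian equations with singular kernels]{Optimal regularity for fractional $p$-Laplacian equations with singular kernels}
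\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded weak solutions of fractional $p$-Laplacian equations with bounded right hand side, whose kernel is given by an arbitrary nondegenerate measure on the sphere. For all $s\in(0,1)$ and $p>1$, we prove that solutions are locally of class $C^{0,\gamma}$ with $\gamma=\min\{1,\frac{sp}{p-1}\}$, up to a logarithmic loss when $sp=p-1$. The exponent is optimal. Such estimates were known for $p=2$ and for the isotropic operator, but not for singular kernels such as that of the fractional orthotropic $p$-Laplacian. The proof rests on a quantitative strong comparison principle between a solution and its translates. When $sp>p-1$, we show moreover that solutions are $C^1$ if $p\ge2$. In contrast, for $p$ close to $1$ and small $s$ with $sp>p-1$, we construct an entire Lipschitz solution of the homogeneous orthotropic equation in $\R^3$ which is not differentiable.
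\end{abstract}

\maketitle

\section{Introduction}\label{s1}

The interior regularity of solutions to a quasilinear elliptic equation depends strongly on how the diffusion is distributed among the directions of space. The gradient of a $p$-harmonic function has long been known to be H\"older continuous. For the orthotropic equation
\[
\sum_{i=1}^N\partial_i\big(|\partial_iu|^{p-2}\partial_iu\big)=0,
\]
ellipticity is lost as soon as one partial derivative vanishes, and progress has been much slower. Lipschitz estimates can be found in Bousquet-Brasco-Leone-Verde \cite{BBLV} for $p\ge2$, and in Bousquet-Brasco-Leone \cite{BBL} for $p<2$. Bousquet-Brasco \cite{BB} proved $C^1$ regularity in the plane. In higher dimensions, this was obtained only very recently, for $p\ge 2$; see Guan-Liang-Wang-Zhou \cite{GLWZ}.

\smallskip
In the nonlocal setting, the distribution of directions is described by a finite even measure $\mu$ on $\Sp$, called the spectral measure. For $s\in(0,1)$ and $p>1$, put
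\[
\nu_\mu(E)=\int_{\Sp}\int_0^\infty \mathbf 1_E(t\theta)\,\frac{{\rm d}t}{t^{1+sp}}\dd\mu(\theta).
\]
Given a symmetric measure $\nu$, for instance $\nu=\nu_\mu$, we consider the equation
\begin{equation}\label{main}
\cL u(x):={\rm P.V.}\int_{\R^N}J\big(u(x)-u(x+y)\big)\dd\nu(y)=f(x),\qquad J(t)=|t|^{p-2}t.
\end{equation}
If $\mu$ is the surface measure, $\cL$ is a multiple of $(-\Delta)_p^s$. If $\mu$ is the sum of the Dirac masses at the vectors $\pm\be_i$ of the canonical basis, we get the fractional orthotropic $p$-Laplacian
\begin{equation}\label{ortho}
\cL u(x)=\sum_{i=1}^N{\rm P.V.}\int_\R\frac{J\big(u(x)-u(x+t\be_i)\big)}{|t|^{1+sp}}\dd t .
\end{equation}

\smallskip
The linear case $p=2$ is well understood. Ros-Oton--Serra \cite{RS} proved that if $\mu$ is not supported in a hyperplane, bounded solutions with bounded $f$ are locally $C^{2s}$, with an arbitrarily small loss when $s=\frac12$. This holds although the Harnack inequality can fail for singular kernels, see Bass-Chen \cite{BC}. For H\"older estimates with singular kernels and measurable coefficients, we refer to \cite{CKa, DK}.

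\smallskip
For $p\ne2$, the sharp theory concerns $(-\Delta)_p^s$ and operators with comparable kernels. H\"older continuity is due to Di Castro-Kuusi-Palatucci \cite{DKP}. Set
\[
\gamma=\min\Big\{1,\frac{sp}{p-1}\Big\}.
\]
Every exponent below $\gamma$ was reached by Brasco-Lindgren-Schikorra \cite{BLS} for $p\ge2$, and by Garain-Lindgren \cite{GL} for $p<2$. Biswas-Topp \cite{BT} attained $\gamma$ itself when $sp\ne p-1$. For $(-\Delta)_p^su=0$, the gradient is H\"older continuous by Giovagnoli-Jesus-Silvestre \cite{GJS} if $2\le p<\frac2{1-s}$, and by Zhang \cite{Z} if $1<p<2$ and $sp>p-1$; see also \cite{X}.

\smallskip
Much less is available when $p\neq2$ and $\mu$ is singular. The closest result that we know is that of Chaker-Kim \cite{CKi}, who proved H\"older continuity with a small unspecified exponent for operators of orthotropic type. The approach of \cite{RS} is linear. The Ishii-Lions method \cite{IL} used in \cite{BT} exploits the jumps in a narrow cone around the segment joining the two points under comparison, and a singular measure may give no mass to this cone.

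\medskip
In this paper we obtain the optimal estimate for every spectral measure and every $p>1$. We allow $\nu$ to be any symmetric Borel measure on $\R^N\setminus\{0\}$ such that, for some spectral measure $\mu$ and some $\lambda,\Lambda>0$,
\begin{equation}\label{H}
\nu\ge\nu_\mu,\qquad \inf_{e\in\Sp}\int_{\Sp}|e\cdot\theta|\dd\mu\ge\lambda,\qquad
\nu(\R^N\setminus B_r)\le\Lambda r^{-sp}\quad\forall\,r>0 .
\end{equation}
For $\nu=\nu_\mu$, this only says that $\mu$ is not supported in a hyperplane, which is necessary for continuity of solutions. Weak solutions are defined in Section \ref{s2}.

\begin{theorem}\label{T1}
Let $N\ge1$, $s\in(0,1)$, $p>1$, and let $\nu$ satisfy \eqref{H}. Let $u\in L^\infty(\R^N)$ be a weak solution of \eqref{main} in $B_2$, with $f\in L^\infty(B_2)$, and set $K=\|u\|_{L^\infty(\R^N)}+\|f\|_{L^\infty(B_2)}^{1/(p-1)}$. Then, after modification on a null set, for $x,x'\in B_{1/2}$ and $r=|x-x'|>0$,
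\[
|u(x)-u(x')|\le CK\times
\begin{cases}
r^{\frac{sp}{p-1}}&\mbox{if } sp<p-1,\\
r\big(1+|\log r|\big)^{\beta}&\mbox{if } sp=p-1,\\
r&\mbox{if } sp>p-1,
\end{cases}
\]
where $C$ and $\beta$ depend only on $N,s,p,\lambda,\Lambda$.
\end{theorem}

The idea is that if the increment $u(x+z)-u(x)$ is almost maximal at some point, it must be almost maximal at the next point $x+z$ as well. This is incompatible with a strictly concave modulus of continuity. The propagation is a quantitative strong comparison principle between $u$ and $u(\cdot+z)$.

As in the strong comparison principles of Jarohs \cite{J} and Ye-Zhang \cite[Lemma 4.1]{YZ}, a gap between the two functions on a distant set acts as a positive source. These authors localize by means of a smooth bump, which for $p<2$ requires $sp<p-1$. We use instead an energy estimate with a high power of a cut-off function, in the spirit of the energy methods for dead cores \cite{ADS}. It works for all $s$ and $p$.

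\smallskip
When $sp>p-1$, the linear theory suggests that the gradient should be continuous. This is true in the superquadratic case.

\begin{theorem}\label{T2}
Let $N\ge1$, $s\in(0,1)$, $p\ge2$, $sp>p-1$, and let $\nu$ satisfy \eqref{H}. If $u\in L^\infty(\R^N)$ is a weak solution of \eqref{main} in an open set $\Omega$, with $f\in L^\infty(\Omega)$, then $u\in C^1(\Omega)$.
\end{theorem}

Our last result shows that the exponent in Theorem \ref{T1} is sharp, and that Theorem \ref{T2} does not extend to all $p>1$. Both examples have $f=0$.

\begin{theorem}\label{T3}
Let $\cL$ be the operator \eqref{ortho}.
\begin{itemize}
\item[(i)] If $N\ge2$ and $sp<p-1$, there is a bounded weak solution of $\cL u=0$ in $B_1$ which is not $C^{0,\gamma'}$ near the origin for any $\gamma'>\gamma$.
\item[(ii)] There is an absolute constant $\eps_0>0$ such that if $N\ge3$ and $0<p-1<sp\le\eps_0$, then $\cL u=0$ has a Lipschitz weak solution in $\R^N$ which is not differentiable at the origin. A truncation of it is a bounded weak solution in $B_2$ with the same property.
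\end{itemize}
\end{theorem}

In the range of (ii), solutions of $(-\Delta)_p^su=0$ are $C^{1,\alpha}$ by \cite{Z}. So the singularity is caused by the kernel, and the Lipschitz regularity of Theorem \ref{T1} is the best possible there.

\begin{remark}
We do not obtain a H\"older modulus for the gradient in Theorem \ref{T2}, and we do not decide differentiability for the remaining values of $p<2$. The power $\beta$ is not optimized, and our constants are not uniform as $s\to1$.
\end{remark}

Section \ref{s2} contains notations and preliminary lemmas. The comparison principle is established in Section \ref{s3}. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{s4}, \ref{s5} and \ref{s6} respectively.

\section{Preliminaries}\label{s2}

\subsection{Notations and definitions}
We adopt the following conventions.
\begin{itemize}
\item $q=\min\{1,p-1\}$, $Q=\max\{1,p-1\}$ and $p'=\frac p{p-1}$. Note that $s<\gamma$.
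\item $\Lip(u)$ is the Lipschitz constant of $u$, and $t_+=\max\{t,0\}$.
\item $\cL_r$ is the operator associated with the restriction of $\nu$ to $B_r$.
\item $\cT_ru(x)=\int_{|y|\ge r}J(u(x)-u(x+y))\dd\nu(y)$, so that $\cL=\cL_r+\cT_r$.
\item Unless otherwise stated, $c,C>0$ depend only on $N,s,p,\lambda,\Lambda$.
\end{itemize}
Summing over dyadic annuli, we see that
\begin{equation}\label{mom}
\int_{|y|<r}|y|^a\dd\nu\le C_ar^{a-sp}\quad(a>sp),\qquad
\int_{|y|\ge r}|y|^a\dd\nu\le C_ar^{a-sp}\quad(a<sp).
\end{equation}
The measure $\nu_t(E)=t^{sp}\nu(tE)$ satisfies \eqref{H} with the same $\mu,\lambda,\Lambda$. If $U(x)=u(x_0+tx)/a$ with $a,t>0$, then
\begin{equation}\label{scal}
\cL^{\nu_t}_RU(x)=t^{sp}a^{1-p}(\cL^\nu_{tR}u)(x_0+tx).
\end{equation}
We omit the superscripts from now on.

\begin{definition}
Let $u\in L^\infty(\R^N)$ satisfy $\int_K\int|u(x)-u(x+y)|^p\dd\nu\dd x<\infty$ for all compact $K\subset\Omega$. We call $u$ a weak solution of \eqref{main} in $\Omega$ if, for all $\varphi\in C_c^\infty(\Omega)$,
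\[
\langle\cL u,\varphi\rangle:=\frac12\iint J\big(u(x)-u(x+y)\big)\big(\varphi(x)-\varphi(x+y)\big)\dd\nu(y)\dd x=\int f\varphi\dd x .
\]
When $sp>p-1$, the same definition applies to any Lipschitz function on $\R^N$.
\end{definition}

Inequalities for $\cL u$ or $\cL_ru$ are understood in the same way, with $\varphi\ge0$. Let
\[
\cE(v)=\frac1{2p}\iint|v(x)-v(x+y)|^p\dd\nu\dd x,\qquad Y=\{v\in L^2(\R^N):\cE(v)<\infty\}.
\]
By mollification, for bounded solutions any $\varphi\in Y$ with compact support in $\Omega$ is an admissible test function. For Lipschitz solutions, so is any compactly supported Lipschitz function vanishing outside $\Omega$.

\subsection{Some preliminary lemmas}
The next inequalities are elementary; see \cite[Lemma 2.7]{YZ} for $p\le2$.

\begin{lemma}\label{Lel}
Let $M>0$ and $-M\le b\le a\le M$. Then
\[
cM^{p-1-Q}(a-b)^Q\le J(a)-J(b)\le CM^{p-1-q}(a-b)^q .
\]
If $p\le2$, one can take $C=2^{2-p}$.
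\end{lemma}

However singular $\mu$ is, there is a basis of directions near which it has polynomial mass.

\begin{lemma}\label{Lth}
There exist $\theta_1,\dots,\theta_N\in\Sp$ such that $|\det(\theta_1,\dots,\theta_N)|\ge c$ and $\mu(B_\rho(\theta_i))\ge c\rho^N$ for all $\rho\in(0,1]$. Consequently, every $e\in\Sp$ can be written as $e=y_1+\dots+y_{2N}$, where
\begin{equation}\label{steps}
1\le|y_l|\le C_0,\qquad \nu\big(B_\rho(y_l)\big)\ge c\rho^{N+1}\quad\mbox{for }0<\rho\le\tfrac12,
\end{equation}
and $C_0$ depends only on $N,s,p,\lambda,\Lambda$.
\end{lemma}

\begin{proof}
For $k\ge0$, let $E_k=\{\theta\in\Sp:\mu(B_{2^{-k}}(\theta))<\tau2^{-kN}\}$. This set is covered by at most $C2^{k(N-1)}$ balls of radius $2^{-k}$ centered in $E_k$, so $\mu(E_k)\le C\tau2^{-k}$. Fix $\tau$ so that $E=\bigcup_kE_k$ satisfies $\mu(E)\le\lambda/4$.

By \eqref{H}, $\mu(\Sp)\le sp\Lambda$. Hence $\mu(\{|e\cdot\theta|>c_0\})\ge\lambda/2$ for every unit vector $e$, where $c_0=\lambda/(2sp\Lambda)$. We can therefore choose inductively $\theta_i\notin E$ at distance at least $c_0$ from the span of $\theta_1,\dots,\theta_{i-1}$. This proves the first assertion.

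Now write $e=\sum t_i\theta_i$, where $|t_i|\le C$, and split $t_i\theta_i=(t_i+C+1)\theta_i-(C+1)\theta_i$. For $t\ge1$, the ball $B_\rho(t\theta_i)$ contains all $r\theta$ with $|r-t|<\rho/2$ and $|\theta-\theta_i|<\rho/(2t)$. As $\nu\ge\nu_\mu$ and $\nu$ is symmetric, \eqref{steps} follows.
\end{proof}

The next two lemmas allow us to work with Lipschitz functions.

\begin{lemma}\label{Lres}
Let $a$ and $g$ be bounded Lipschitz functions, with $\inf a>0$ and $g$ compactly supported. The unique minimizer $v\in Y$ of $\cE(v)+\frac12\int a(v-g)^2$ solves $\cL v+a(v-g)=0$, is Lipschitz, and satisfies $\|v\|_\infty\le\|g\|_\infty$. If $a$ is constant, then $\Lip(v)\le\Lip(g)$.
\end{lemma}

\begin{proof}
The functional is strictly convex, coercive and lower semicontinuous on $L^2$. So $v$ exists, and the equation holds for all test functions in $Y$. Testing with $(\pm v-\|g\|_\infty)_+$ gives the bound. Write $v^h=v(\cdot+h)$, and similarly for $a$ and $g$. Then
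\[
\cL v^h-\cL v+a(v^h-v)=a(g^h-g)-(a^h-a)(v^h-g^h)\le aL|h|,
\]
where $L=\Lip(g)+2\|g\|_\infty\Lip(a)/\inf a$. We test with $(v^h-v-L|h|)_+$. Since $J$ is increasing, we obtain $v^h-v\le L|h|$.
\end{proof}

\begin{lemma}\label{Lapp}
Let $u$ be a weak solution of \eqref{main} in $B_2$, with $|u|\le1$ and $|f|\le1$. There are Lipschitz functions $u_k$ on $\R^N$ such that $|u_k|\le C$ in $\R^N$, $|\cL u_k|\le C$ in $B_1$, and $u_k\to u$ weakly in $L^2(B_1)$.
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ in $B_{7/4}$. Then $\bar u=\chi u\in Y$, and $\cL_{1/4}\bar u=\cL_{1/4}u$ in $B_{3/2}$. Hence $\cL\bar u=\bar f$ in $B_{3/2}$, with $|\bar f|\le C$. Put $g=\bar u+\bar f\mathbf 1_{B_1}$. By strict convexity, $\bar u$ is the only minimizer of
\[
I(v)=\cE(v)+\frac12\int_{B_1}(v-g)^2\dd x
\]
among the functions $v\in Y$ which equal $\bar u$ outside $B_1$.

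Let $a_k=1+k\min\{1,\dist(\cdot,B_1)\}$, and choose $g_k\in C_c^\infty(\R^N)$ with $|g_k|\le C$ and $k\|g_k-g\|_{L^2}^2\to0$. Let $u_k$ be given by Lemma \ref{Lres} for $a_k$ and $g_k$. It satisfies the required bounds. Comparison with $\bar u$ yields
\[
\limsup_{k\to\infty}\Big(\cE(u_k)+\frac12\int a_k(u_k-g_k)^2\dd x\Big)\le I(\bar u).
\]
Thus $(u_k)$ is bounded in $L^2$, and any weak limit point $v$ equals $\bar u$ outside $B_1$ and satisfies $I(v)\le I(\bar u)$. So $v=\bar u$.
\end{proof}

\section{Quantitative comparison principle}\label{s3}

Given a function $W\ge0$ and numbers $0<\delta\le1$, $0<\rho\le\frac12$, $m>2$, we use the test function
\begin{equation}\label{test}
\varphi=\phi\,\zeta^m,\qquad \phi=(\delta-W)_+,\qquad \zeta(x)=(\rho-|x|)_+ .
\end{equation}
By H\"older's inequality,
\begin{equation}\label{hol}
\int\phi\zeta^{m-2}\dd x\le\Big(\int\varphi\dd x\Big)^{1-\frac2m}\big(\delta|B_\rho|\big)^{\frac2m}.
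\end{equation}

\begin{lemma}\label{Lcac}
Let $0<r\le\frac12$, and let $W\ge0$ be Lipschitz in $B_1$. For $x,x+y\in B_1$ and $|y|<r$, suppose that the Borel function $D(x,y)=-D(x+y,-y)$ has the sign of $W(x)-W(x+y)$ or vanishes, and that
\[
|D(x,y)|\le A|y|^{s(p-1-q)}|W(x)-W(x+y)|^q .
\]
Then, with $C$ depending also on $A$ and $m$,
\begin{align*}
&\frac12\iint_{|y|<r}D(x,y)\big(\varphi(x)-\varphi(x+y)\big)\dd\nu\dd x\\
&\qquad\le C\delta^q\int\phi\zeta^{m-2}\dd x-\iint_{|y|<r,\;W(x+y)\ge\delta}\varphi(x)|D(x,y)|\dd\nu\dd x .
\end{align*}
\end{lemma}

\begin{proof}
A prime will indicate evaluation at $x+y$. By symmetry, the left hand side is the integral of $|D|(\varphi'-\varphi)$ over the pairs with $W<W'$. The pairs with $W'\ge\delta$ have $\varphi'=0$, and they give the last term.

Among the other pairs, we need only consider those with $\varphi'>\varphi$. For these, $0<\phi'<\phi$ and $\phi'>\phi(\zeta/\zeta')^m$. Since $1-(\zeta/\zeta')^m\le m|y|/\zeta'$, we get
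\[
W'-W=\phi-\phi'\le\frac{m\delta|y|}{\zeta'},\qquad \varphi'-\varphi\le\frac{m|y|}{\zeta'}\,\varphi' .
\]
Therefore
\[
|D|(\varphi'-\varphi)\le C\delta^q|y|^{s(p-1-q)+1+q}\,\phi'(\zeta')^{m-1-q}.
\]
The power of $|y|$ equals $sp+(1-s)(1+q)>sp$, and $\zeta^{m-1-q}\le\zeta^{m-2}$. We conclude by \eqref{mom}.
\end{proof}

It follows that two ordered functions cannot come very close where their difference has a positive source.

\begin{lemma}\label{Lpos}
Let $U,V$ be Lipschitz in $B_1$, with $C^{0,s}$ seminorms at most $A$, and let $0<r,\rho\le\frac12$, $0<\delta\le1$. Assume that $W=V-U\ge0$ in $B_1$ and $W(0)\le\delta/2$. Suppose that
\[
\cL_rV-\cL_rU\ge g\quad\mbox{in }B_\rho,
\]
where $g$ is bounded and $g\ge\Gamma$ in $B_\rho\cap\{W<\delta\}$ for some constant $\Gamma$. Then $\Gamma\rho^2\le C\delta^{q/2}$, with $C$ depending also on $A$.
\end{lemma}

\begin{proof}
We may assume $\Gamma>0$. Take $m=4N/(sq)$. By Lemma \ref{Lel}, we can apply Lemma \ref{Lcac} to
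\begin{equation}\label{D}
D(x,y)=J\big(V(x)-V(x+y)\big)-J\big(U(x)-U(x+y)\big).
\end{equation}
This gives $\Gamma\int\varphi\le C\delta^q\int\phi\zeta^{m-2}$. On the other hand, $\phi\ge\delta/4$ and $\zeta\ge\rho/2$ in the ball of radius $c\rho\delta^{1/s}$, so that $\int\varphi\ge c\,\delta^{1+N/s}\rho^{m+N}$. By \eqref{hol},
\[
\Gamma\le C\delta^q\big(\delta^{N/s}\rho^m\big)^{-2/m}=C\delta^{q/2}\rho^{-2}.\qedhere
\]
\end{proof}

We now apply Lemma \ref{Lpos} to a function and its translate, along the chain given by Lemma \ref{Lth}.

\begin{proposition}\label{Pinc}
There exist $R_0>1$ and $\kappa\in(0,1)$, depending only on $N,s,p,\lambda,\Lambda$, with the following property. Let $R\ge R_0$, $0<\eps\le1$ and $e\in\Sp$. Let $v$ be Lipschitz in $B_{3R}$, and put $\Delta(x)=v(x+e)-v(x)$. Assume that
\begin{itemize}
\item[(a)] $|v(x)-v(x')|\le\max\{|x-x'|^s,|x-x'|^\gamma\}$ for $x,x'\in B_{3R}$;
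\item[(b)] $|\cL_Rv|\le\eps$ in $B_R$;
\item[(c)] $\Delta(x)\le\Delta(0)+\eps|x|$ in $B_{2R}$.
\end{itemize}
Then $\Delta(e)\ge\Delta(0)-C\eps^\kappa$.
\end{proposition}

\begin{proof}
Let $y_l$ be as in \eqref{steps}, $x_0=0$ and $x_l=y_1+\dots+y_l$, so that $x_{2N}=e$. Take $R_0=2NC_0+2$, and set
\[
U=v(\cdot+e),\qquad V=v+\Delta(0)+\eps R_0,\qquad W=V-U .
\]
Then $W(0)=\eps R_0$, and $\eps(R_0-|x|)\le W(x)\le C$ in $B_{2R}$. It suffices to find $\kappa_0\in(0,1)$ such that
\begin{equation}\label{claim}
W(x_l)\le C\big(W(x_{l-1})+\eps\big)^{\kappa_0}\quad\mbox{for }1\le l\le2N,
\end{equation}
since iteration then gives $W(e)\le C\eps^\kappa$ with $\kappa=\kappa_0^{2N}$.

Put $\tau=W(x_l)$ and $\delta=2W(x_{l-1})+\eps$. We may suppose that $\delta\le\min\{1,\tau/4\}$, as \eqref{claim} is trivial otherwise. By (a), there is $\rho=c\tau^{1/s}\le\frac14$ such that $W\ge\tau/2$ in $B_{2\rho}(x_l)$. Let $D$ be as in \eqref{D}, and let $x\in B_\rho(x_{l-1})$ satisfy $W(x)<\delta$.

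If $y\in B_\rho(y_l)$, then $W(x)-W(x+y)\le-\tau/4$. Lemma \ref{Lel} gives $D(x,y)\le-c\tau^Q$.

For any $y$ with $\frac12\le|y|<R$, we have
\[
W(x)-W(x+y)\le\min\{2,\delta+\eps|y|\}\le3(\delta|y|)^{\gamma/2}.
\]
Hence, by (a) and Lemma \ref{Lel},
\[
D(x,y)\le C\delta^{\gamma q/2}|y|^{\gamma(p-1)-\gamma q/2}.
\]
The last exponent is less than $sp$, because $\gamma(p-1)\le sp$. Using \eqref{mom} and \eqref{steps}, we find that for such $x$,
\[
g(x):=-2\eps-\int_{\frac12\le|y|<R}D(x,y)\dd\nu(y)\ge c\tau^Q\rho^{N+1}-C\delta^{\gamma q/2}.
\]
By (b), $\cL_{1/2}V-\cL_{1/2}U\ge g$ in $B_\rho(x_{l-1})$. Lemma \ref{Lpos}, centered at $x_{l-1}$, yields $\tau^Q\rho^{N+3}\le C\delta^{\gamma q/2}$. As $\rho=c\tau^{1/s}$, this proves \eqref{claim}.
\end{proof}

\section{H\"older and Lipschitz estimates}\label{s4}

We combine Proposition \ref{Pinc} with concave moduli of the kind used in \cite{IL, BT}.

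\begin{proof}[\bf Proof of Theorem \ref{T1}]
A modulus of continuity is preserved under weak limits in $L^2$. By homogeneity and Lemma \ref{Lapp}, we may thus assume that $u$ is Lipschitz in $\R^N$, $|u|\le1$, and $|\cL u|\le1$ in $B_1$. Our bounds will not depend on $\Lip(u)$.

For $0<r\le1$, define
\[
\omega(r)=\begin{cases}
r^\gamma&\mbox{if }sp<p-1,\\
r\big(\frac\beta{1-s}+|\log r|\big)^\beta&\mbox{if }sp=p-1,\\
r/(1+r^{\alpha_0})&\mbox{if }sp>p-1,
\end{cases}
\]
where $\beta=\frac2{\kappa(p-1)}$ and $\alpha_0=\frac12\min\{1-s,\kappa(sp-p+1)\}$. For $\eta>0$, let $\omega_\eta(r)=\omega(r)+\eta r^s$ on $(0,1]$, and $\omega_\eta(r)=\omega_\eta(1)$ for $r>1$. The quotients $\omega(r)/r^s$ and $\omega_\eta(r)/r^s$ are nondecreasing on $(0,1]$, while $\omega_\eta(r)/r^\gamma$ is nonincreasing on $(0,\infty)$. In particular, for $h\le\frac12$,
\begin{equation}\label{gain}
2-\frac{\omega_\eta(2h)}{\omega_\eta(h)}\ge2-\frac{\omega(2h)}{\omega(h)}=:\chi(h).
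\end{equation}
In the three cases, $\chi(h)$ is bounded below by $c$, $c/|\log h|$ and $ch^{\alpha_0}$ respectively.

Set $d(x)=1-|x|$ and
\[
M=\sup_{x\in B_1,\;z\ne0}\frac{u(x+z)-u(x)}{\omega_\eta(|z|/d(x))}.
\]
We claim that $M\le C$, independently of $\eta$. The theorem follows by letting $\eta\to0$.

Suppose that $M$ is large. The quotient is at most $2/\omega(1)$ if $|z|\ge d(x)$, and at most $\eta^{-1}\Lip(u)|z|^{1-s}$ otherwise. So $M$ is finite and is attained at some $(x_0,z)$. Write
\[
t=|z|,\quad e=z/t,\quad h=t/d(x_0),\quad a=M\omega_\eta(h).
\]
Since $a\le2$, the number $h$ is as small as we wish when $M$ is large.

Consider $v(x)=u(x_0+tx)/(2a)$ and $R=1/(6h)$. For $x\in B_{3R}$, we have $d(x_0+tx)\ge(1-h|x|)d(x_0)\ge d(x_0)/2$. Therefore, for $x,x'\in B_{3R}$,
\[
|v(x)-v(x')|\le\frac{\omega_\eta(2h|x-x'|)}{2\omega_\eta(h)}\le\max\{|x-x'|^s,|x-x'|^\gamma\}.
\]
In the same way, $\Delta(0)=\frac12$ and
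\[
\Delta(x)\le\frac1{2(1-h|x|)}\le\Delta(0)+h|x|\quad\mbox{in }B_{2R}.
\]
Finally $|\cL_{tR}u|\le Cd(x_0)^{-sp}$ in $B_1$, so that $|\cL_Rv|\le Ch^{sp}a^{1-p}$ in $B_R$ by \eqref{scal}. Hence Proposition \ref{Pinc} applies with
\[
\eps=h+Ch^{sp}\big(M\omega(h)\big)^{1-p}\le h+CM^{1-p}.
\]
It gives $v(2e)-v(0)\ge1-C\eps^\kappa$. By the definition of $M$, we also have $v(2e)-v(0)\le\omega_\eta(2h)/(2\omega_\eta(h))$. Then \eqref{gain} yields $\chi(h)\le C\eps^\kappa$. In the three cases this implies, respectively,
\[
c\le(h+M^{1-p})^\kappa,\qquad \frac c{|\log h|}\le\frac1{|\log h|^2},\qquad ch^{\alpha_0}\le h^{2\alpha_0}.
\]
Each of these is false for large $M$, which proves the claim.
\end{proof}

\section{Continuity of the gradient}\label{s5}

In this section $sp>p-1$, so that $\gamma=1$. We write $\alpha=\kappa(sp-p+1)$ and
\[
\partial_e^tu(x)=\frac{u(x+te)-u(x)}t .
\]
We first show that derivatives are controlled by difference quotients at a fixed scale.

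\begin{lemma}\label{Lsl}
Suppose that $u$ is Lipschitz near $x_0$, and that $\cL_{r_0}u$ is bounded near $x_0$ for every small $r_0>0$. Then there is $C_1$ such that for all small $r>0$, all $t\in(0,1]$ and all $e\in\Sp$,
\[
\esup_{B_r(x_0)}\partial_eu\le\max_{\overline B_{2r}(x_0)}\partial_e^{tr}u+C_1t^\alpha .
\]
\end{lemma}

\begin{proof}
By \eqref{mom}, $r^{sp-p+1}\cL_ru$ is bounded near $x_0$ uniformly for small $r$. After using \eqref{scal} and dividing by a constant independent of $r$, we may suppose that $x_0=0$, $r=1$, that $u$ is $1$-Lipschitz in $\overline B_4$, and that $|\cL_{1/3}u|\le1$ in $B_3$. Let
\[
S(t)=\max_{\overline B_3}\big(\partial_e^tu-3\dist(\cdot,B_1)\big).
\]
As $|\partial_e^tu|\le1$, the maximum is attained at some $\bar x$ with $|\bar x|\le\frac53$. For small $t$, Proposition \ref{Pinc} applies to $u(\bar x+t\,\cdot)/t$, with $R=1/(3t)$ and $\eps=Ct^{sp-p+1}$. It gives $\partial_e^{2t}u(\bar x)\ge\partial_e^tu(\bar x)-Ct^\alpha$. Enlarging $C$, we get $S(t)\le S(2t)+Ct^\alpha$ for all $t\le\frac12$. Hence $S(2^{-k}t)\le S(t)+Ct^\alpha$ for every $k$, and we let $k\to\infty$.
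\end{proof}

The following rigidity result is the only place where $p\ge2$ is used.

\begin{proposition}\label{Prig}
Let $p\ge2$, and assume that $\be_1,\dots,\be_N\in\supp\mu$. Let $v$ be a $1$-Lipschitz solution of $\cL v=0$ in $\R^N$, with $v(0)=0$. If $e\in\Sp$ and $\esup_{B_r}\partial_ev=1$ for every $r>0$, then $v(x)=e\cdot x$.
\end{proposition}

\begin{proof}
At points of differentiability, set $W=1-\partial_ev$, so that $W\ge\frac12|\nabla v-e|^2$. The set
\[
Z=\Big\{x:\einf_{B_r(x)}W=0\mbox{ for all }r>0\Big\}
\]
is closed and contains $0$. We claim that
\begin{equation}\label{line}
x+T\theta\in Z\quad\mbox{and}\quad v(x+T\theta)=v(x)+T\,e\cdot\theta
\end{equation}
whenever $x\in Z$, $T>0$, $\theta\in\supp\mu$ and $e\cdot\theta\ne0$.

Admit this for the moment. Moving successively along the axes $\be_i$ with $e\cdot\be_i\ne0$, we obtain $v(Te)=T$ for all $T\in\R$. As in \cite{CE}, the Lipschitz bound gives $T-|x-Te|\le v(x)\le|x+Te|-T$, and $v(x)=e\cdot x$ follows by letting $T\to\infty$.

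By translation, it is enough to prove \eqref{line} for $x=0$.

\smallskip\noindent
{\bf Step 1: An energy estimate.} Define
\[
E_\delta(x)=\int|v(x)-v(x+y)|^{p-2}\big(W(x+y)-\delta\big)_+\dd\nu(y).
\]
With the notation \eqref{test}, we show that
\begin{equation}\label{en}
\int\varphi E_\delta\dd x\le C_m\delta\int\phi\zeta^{m-2}\dd x .
\end{equation}
For $h>0$, let $W_h=1-\partial_e^hv\ge0$, and let $\phi_h,\varphi_h$ be the corresponding functions in \eqref{test}. Let $hD_h$ be given by \eqref{D} with $V=v$ and $U=v(\cdot+he)$. Then
\[
D_h(x,y)=k_h(x,y)\big(W_h(x)-W_h(x+y)\big),
\]
where $0\le k_h\le(p-1)|y|^{p-2}$ and $k_h\to(p-1)|v(x)-v(x+y)|^{p-2}$ as $h\to0$.

We test $\cL V-\cL U=0$ with $\varphi_h$. For $|y|<\frac12$ we use Lemma \ref{Lcac}. For $|y|\ge\frac12$ and $W_h(x)<\delta$, we use \eqref{mom} and
\[
D_h(x,y)\le(p-1)\delta|y|^{p-2}-k_h(x,y)\big(W_h(x+y)-\delta\big)_+ .
\]
The result is
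\[
\iint\varphi_h(x)k_h(x,y)\big(W_h(x+y)-\delta\big)_+\dd\nu\dd x\le C_m\delta\int\phi_h\zeta^{m-2}\dd x .
\]
Since $W_h\to W$ a.e., Fatou's lemma gives \eqref{en}.

\smallskip\noindent
{\bf Step 2: Points of small energy.} Fix a small $\rho>0$. In this step the constants may depend on $\rho$ and $v$, and $\delta$ is small. By Lemma \ref{Lsl}, for $h=c\delta^{1/\alpha}$ there is a point of $\overline B_{\rho/4}$ where $W_h\le\delta/4$. As $\Lip(W_h)\le2/h$, we have $W_h\le\delta/2$ in the ball $B$ of radius $\delta h/8$ around this point. Now $W_h$ is an average of translates of $W$, so
\[
\int_{B_{\rho/2}}\phi\dd x\ge\int_B(\delta-W_h)\dd x\ge c\delta^{1+n_0},\qquad n_0=N+\frac N\alpha .
\]
Take $m=4n_0$. From \eqref{hol} and \eqref{en}, we deduce $\int\varphi E_\delta\le C\delta^{1/2}\int\varphi$. Thus $W<\delta$ and $E_\delta\le C\delta^{1/2}$ on a subset of $B_\rho$ of positive measure.

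Letting $\delta\to0$ and then $\rho\to0$, we find $x_k\to0$ and $\delta_k\to0$ with $W(x_k)<\delta_k$ and $E_{\delta_k}(x_k)\to0$. By Fubini's theorem, we may require $v$ to be differentiable at $x_k$, and at $x_k+y$ for $\nu$-a.e.\ $y$. Recall that $\nu\ge\nu_\mu$. Along a subsequence, for $\mu$-a.e.\ $\theta$,
\begin{equation}\label{ray}
\int_0^\infty|v(x_k+t\theta)-v(x_k)|^{p-2}\big(W(x_k+t\theta)-\delta_k\big)_+\frac{{\rm d}t}{t^{1+sp}}\to0,
\end{equation}
and $v$ is differentiable at almost every point of these rays.

\smallskip\noindent
{\bf Step 3: Propagation along a ray.} Fix such a $\theta$ with $e\cdot\theta\ne0$, and fix $T>0$. Put
\[
g_k(t)=\frac{v(x_k+t\theta)-v(x_k)}{e\cdot\theta}.
\]
At $t=0$ and for a.e.\ $t>0$, there holds $|g_k'(t)-1|^2\le2W(x_k+t\theta)/(e\cdot\theta)^2$. For large $k$, there is thus a largest $t_k\in(0,T]$ such that $g_k(t)\ge t/2$ on $[0,t_k]$. On $(0,t_k)$,
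\[
g_k(t)^{p-2}t^{-1-sp}\ge2^{2-p}\,T^{p-2-sp}/t_k .
\]
So \eqref{ray} implies $\frac1{t_k}\int_0^{t_k}W(x_k+t\theta)\dd t\to0$, whence $g_k(t_k)/t_k\to1$. This forces $t_k=T$ for large $k$, and gives $v(T\theta)=T\,e\cdot\theta$.

Moreover, there are points of differentiability tending to $T\theta$ along which $W\to0$. The value of $W$ at such a point is not less than its essential infimum on any neighborhood. Hence $T\theta\in Z$. Since $Z$ is closed and $v$ is continuous, \eqref{line} extends to every $\theta\in\supp\mu$ with $e\cdot\theta\ne0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
An invertible linear change of variables preserves \eqref{H}, with different $\mu,\lambda,\Lambda$. So we may assume that $\be_1,\dots,\be_N\in\supp\mu$. By Theorem \ref{T1}, $u$ is locally Lipschitz in $\Omega$. It suffices to prove that at each point of $\Omega$, say $0$, the essential oscillation of $\nabla u$ on $B_r$ tends to $0$ with $r$.

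Let $L=\lim_{r\to0}\|\nabla u\|_{L^\infty(B_r)}$. If $L=0$ there is nothing to prove, so we normalize $L=1$. By compactness of $\Sp$, there is a unit vector $e$ such that $\esup_{B_r}\partial_eu\ge1$ for all small $r$.

Choose $r_k\to0$ such that $u_k=(u(r_k\,\cdot)-u(0))/r_k$ converges locally uniformly to a $1$-Lipschitz function $v$, and $\nu_{r_k}$ converges vaguely in $\R^N\setminus\{0\}$. The limit measure satisfies \eqref{H} with the same $\mu$. Let $\varphi\in C_c^\infty(\R^N)$. Since $u$ is bounded, and Lipschitz near $0$, for large $k$ we have
\[
\Big|\int J\big(u_k(x)-u_k(x+y)\big)\big(\varphi(x)-\varphi(x+y)\big)\dd x\Big|\le C_{u,\varphi}\min\{|y|^p,|y|^{p-1}\}.
\]
These integrals converge locally uniformly in $y$. The right hand side of the equation for $u_k$ is $O(r_k^{sp-p+1})$. By \eqref{mom} we can pass to the limit, and $\cL v=0$ in $\R^N$ for the limit measure.

Apply Lemma \ref{Lsl} to $u$ with $r=\rho r_k$, and let $k\to\infty$. For all $\rho>0$ and $t\in(0,1]$,
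\[
1\le\max_{\overline B_{2\rho}}\partial_e^{t\rho}v+C_1t^\alpha\le\esup_{B_{4\rho}}\partial_ev+C_1t^\alpha .
\]
So $v(x)=e\cdot x$ by Proposition \ref{Prig}. We now apply Lemma \ref{Lsl} in the direction $-e$, with $r=r_k$. Letting $k\to\infty$ and then $t\to0$, we get $\lim_{r\to0}\einf_{B_r}\partial_eu\ge1$. As $L=1$, it follows that $\|\nabla u-e\|_{L^\infty(B_r)}\to0$.
\end{proof}

\section{Counterexamples}\label{s6}

From now on, $\cL$ is the operator \eqref{ortho}.

\begin{proof}[\bf Proof of Theorem \ref{T3}(i)]
Let $g$ be the characteristic function of $\{x_1>0,\,x_2>2\}$. Among the functions equal to $g$ outside $B_1$, minimize the energy $\cE$ restricted to the pairs having a point in $B_1$. By truncation and the direct method, there is a minimizer with $0\le u\le1$. It is a weak solution in $B_1$, and it is continuous there by Theorem \ref{T1}.

Suppose that $u$ is $C^{0,\gamma'}$ near $0$, where $\gamma'(p-1)>sp$. For small $r$, the integral $\cL_ru$ then converges absolutely and is continuous near $0$. So $\cT_ru$ agrees a.e.\ with a continuous function near $0$. However, by dominated convergence, $\cT_ru(x)$ has limits as $x\to0$ from $\{x_1<0\}$ and from $\{x_1>0\}$. They differ by
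\[
\big[J(u(0))-J(u(0)-1)\big]\int_2^\infty t^{-1-sp}\dd t>0,
\]
which is a contradiction.
\end{proof}

For part (ii), it is enough to treat $N=3$, since we can add dummy variables. We write $\sigma=sp$ and assume $0<p-1<\sigma\le\eps_0$, with $\eps_0$ small. In the rest of this section, $C$ denotes absolute constants. We will use that $(p')^{p-1}\to1$ as $p\to1$.

The planes $\{x_i=x_j\}$ cut $\R^3$ into six chambers. We call even the chamber $\Sigma=\{x_1>x_2>x_3\}$ and its images under cyclic permutations, and odd the other three. Let
\[
\Theta(x)=\pm\min_{i<j}|x_i-x_j|,
\]
with the plus sign in the even chambers. Denote by $\mathcal A$ the set of $\sqrt2$-Lipschitz functions which are invariant under translations along $(1,1,1)$ and change sign when two coordinates are exchanged. Then $\Theta\in\mathcal A$, and
\begin{equation}\label{up}
|u|\le|\Theta|\quad\mbox{for all }u\in\mathcal A .
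\end{equation}
Since $\sigma>p-1$, \eqref{mom} shows that $\langle\cL u,\varphi\rangle$ is continuous under locally uniform convergence of uniformly Lipschitz functions.

\begin{lemma}\label{Lex}
For each $\eps>0$, there is $u\in\mathcal A$ such that $u-\Theta$ is bounded and
\begin{equation}\label{pen}
\cL u=\eps(\Theta-u)\quad\mbox{in }\R^3 .
\end{equation}
\end{lemma}

\begin{proof}
On functions invariant along $(1,1,1)$, $\cL$ acts as an operator of the form \eqref{main} in the plane $P=\{x_1+x_2+x_3=0\}$, whose measure is the projection of $\nu$. Apply Lemma \ref{Lres} in $P$, with $a=\eps$ and with $g$ the truncation of $\Theta$ between $\pm(R-|x|)_+$. By uniqueness of the minimizer, we get an element of $\mathcal A$. A limit as $R\to\infty$ solves \eqref{pen}. Testing \eqref{pen} with the translates of a fixed mollifier, we see that the local averages of $u-\Theta$ are bounded. This function is Lipschitz, so it is bounded.
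\end{proof}

We shall bound $u$ from below in $\Sigma$, uniformly in $\eps$. For $a,b>0$, let
\[
\psi(a,b)=(a+b)\,G\Big(\frac a{a+b}\Big),\qquad G(\tau)=\frac{1-|1-2\tau|^{p'}}{2p'} .
\]
Note that $\psi$ is symmetric. Define $\Psi(x)=\psi(x_1-x_2,x_2-x_3)$ in $\Sigma$, extend it to the even chambers by cyclic symmetry, and put $\Psi=\Theta$ elsewhere.

\begin{lemma}\label{Lpsi}
Let $\tau=\frac a{a+b}$ and $H(\tau)=G(\tau)-\tau G'(\tau)$. Then $H$ increases from $0$ to $1$ on $[0,1]$, and
\begin{gather}
\frac{\min\{a,b\}}{p'}\le\psi<\min\{a,b\},\qquad a-\psi\le\frac{p'a^2}{a+b},\label{ps1}\\
\partial_b\psi=H(\tau),\qquad \frac{\tau^2}{2p'}\le H(\tau)\le p'\tau^2,\label{ps2}\\
\big|\partial_bJ(\partial_b\psi)\big|\le\frac{8H(\tau)^{p-1}}{a+b},\qquad J(\partial_a\psi-\partial_b\psi)=1-2\tau .\label{ps3}
\end{gather}
\end{lemma}

\begin{proof}
Put $k=p'-1=\frac1{p-1}$. We have $J(G')=1-2\tau$ and $G''=-2k|1-2\tau|^{k-1}$, and so $H(\tau)=\int_0^\tau t|G''(t)|\dd t$. The concavity of $G$ and the bound $|G''|\le2k$ give \eqref{ps1} and the upper bound on $H$.

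On $[0,\frac12]$, $|G''|$ is decreasing. Hence $\tau^2|G''|\le2H$ there, and $H/\tau^2$ is nonincreasing. As $H(\frac12)=\frac1{2p'}$ and $H$ is increasing, the lower bound on $H$ follows.

The first inequality in \eqref{ps3} amounts to $(p-1)\tau^2|G''|\le8H$, which we have just seen for $\tau\le\frac12$. For $\tau\ge\frac12$, let $y=2\tau-1$. Then $(p-1)|G''|=2y^{k-1}$ and $H\ge\max\{\frac1{2p'},\frac12y^k\}$. If $y\ge\frac12$, then $2y^{k-1}\le4y^k\le8H$. If $y\le\frac12$, then $2y^{k-1}\le2^{2-k}\le4/p'\le8H$.
\end{proof}

In particular, $\Psi$ is Lipschitz. Given a point $x^0$ and a function $w$, we write
\[
F_j^w(t)=J\big(w(x^0)-w(x^0+t\be_j)\big)+J\big(w(x^0)-w(x^0-t\be_j)\big).
\]
A difference quotient is an average of derivatives. Therefore, if $t\mapsto J(\partial_jw(x^0+t\be_j))+At$ is nondecreasing on $(-t_0,t_0)$ for some $A\ge0$, then
\begin{equation}\label{loc}
F_j^w(t)\le2At^p\quad\mbox{for }0<t\le t_0 .
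\end{equation}

\begin{lemma}\label{Lbar}
Let $x^0=(a,0,-b)$, with $0<a\le b$ and $a+b=1$. If $\eps_0$ is small, then for $0<t,r\le\frac14$, we have $F_1^\Psi(t)+F_2^\Psi(t)\le Ct^p$ and
\[
\int_r^\infty\frac{F_1^\Psi+F_2^\Psi}{t^{1+\sigma}}\dd t\le\frac{e^{-4}}{4\sigma},\qquad
\int_r^\infty\frac{F_3^\Psi}{t^{1+\sigma}}\dd t\le-\frac{a^{2(p-1)}}{2\sigma}.
\]
\end{lemma}

\begin{proof}
We consider three ranges of $t$.

\smallskip\noindent
{\sl Case 1: $t\le\frac14$.} The three segments lie in $\{x_1-x_3\ge\frac34,\ x_2-x_3\ge\frac14\}$, and the third one lies in $\Sigma$. The first two may cross the plane $\{x_1=x_2\}$, where $\Psi$ is $C^1$. Beyond it, $\Psi=\max\{x_1-x_2,x_3-x_1\}$ is convex. By \eqref{ps2}, \eqref{ps3} and \eqref{loc},
\[
F_1^\Psi+F_2^\Psi\le Ct^p,\qquad F_3^\Psi\le Ca^{2(p-1)}t^p .
\]

\noindent
{\sl Case 2: $\frac14\le t\le3$.} On the whole of the first two lines, $|\Psi|\le1$, so $F_1^\Psi,F_2^\Psi\le2^p$. On the third line,
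\[
\Psi(x^0)-\Psi(a,0,x_3)\le a-\Psi(a,0,x_3)\le\frac{p'a^2}{|x_3|}.
\]
This follows from \eqref{ps1} if $x_3\notin[0,a]$, and from $\Psi\ge-a/2$ otherwise. Since $|x_3|^{1-p}$ is locally integrable, this range contributes at most $C$ to the first integral and at most $Ca^{2(p-1)}$ to the second.

\smallskip\noindent
{\sl Case 3: $t\ge3$.} Both points $x^0\pm t\be_3$ are in even chambers. By \eqref{ps2},
\[
\Psi(x^0\pm t\be_3)\ge\psi(a,b+1)\ge\Psi(x^0)+\frac{a^2}{8p'} .
\]
Similarly, $\Psi(x^0\pm t\be_1)\ge\Psi(x^0)+b^2/(8p')$. Hence
\[
F_1^\Psi+F_2^\Psi\le2^p-2(32p')^{1-p},\qquad F_3^\Psi\le-2(8p')^{1-p}a^{2(p-1)}.
\]

Recall that $\int_3^\infty t^{-1-\sigma}\dd t=3^{-\sigma}/\sigma$. As $\eps_0\to0$, the two integrals are therefore at most $C+o(1)/\sigma$ and $\big(C-(2-o(1))/\sigma\big)a^{2(p-1)}$ respectively. This proves the lemma.
\end{proof}

The negative term in Lemma \ref{Lbar} vanishes as $a\to0$, so $\Psi$ is not a subsolution near $\partial\Sigma$. There we will use the antisymmetry of $u$ itself.

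\begin{proposition}\label{Plow}
If $\eps_0$ is small, every function $u$ as in Lemma \ref{Lex} satisfies $u\ge\Psi$.
\end{proposition}

\begin{proof}
We start with a consequence of Lemma \ref{Lpos}. Let $V,U$ be Lipschitz in $\R^3$, with $\cL V=f$ continuous. Suppose that $V-U$ has a global minimum at $x^0$, and that $\cL_rU\le Ar^{p-\sigma}$ near $x^0$ for some $A$ and all small $r$. Then
\begin{equation}\label{visc}
f(x^0)\le\liminf_{r\to0}\cT_rV(x^0).
\end{equation}
Indeed, $\cT_rV$ is continuous. If \eqref{visc} failed, we would have $\cL_rV-\cL_rU\ge\Gamma>0$ near $x^0$ for some small $r$. After adding a constant to $U$, this contradicts Lemma \ref{Lpos} as $\delta\to0$.

Now assume that $M=\sup(\Psi-u)>0$. It is finite, because $\Psi\le\Theta$. By \eqref{up}, $\Psi\le u$ outside the even chambers. So there is a maximizing sequence $x^k$ in $\Sigma\cap P$.

\smallskip\noindent
{\bf Step 1: The supremum is attained.} Suppose that $|x^k|\to\infty$. The function $\Theta-\Psi$ is homogeneous of degree one, positive in $\Sigma$, and bounded along $x^k$. Hence $x^k/|x^k|$ approaches $\partial\Sigma$. Along a subsequence, $\Theta$ coincides with a fixed linear function $\ell$ on balls around $x^k$ whose radii tend to infinity.

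A limit $v$ of $u(x^k+\cdot)-\Theta(x^k)$ then solves $\cL v=\eps(\ell-v)$. The difference $v-\ell$ is bounded, and $v(0)\le-M$. Taking a further limit of translates, we may assume that $v-\ell$ attains a negative minimum. At that point $\cT_rv\le\cT_r\ell=0$, which contradicts \eqref{visc} with $U=\ell$.

Thus $M$ is attained at some $x^0\in\Sigma$. Replacing $u$ by $u(t\,\cdot)/t$ only changes $\eps$ and $M$. The map $x\mapsto-(x_3,x_2,x_1)$ preserves $\Sigma$, $\Theta$, $\Psi$, $\mathcal A$ and the equation. After a translation along $(1,1,1)$, we may therefore suppose that $x^0=(a,0,-b)$ is as in Lemma \ref{Lbar}. By \eqref{ps3} and \eqref{loc}, we can apply \eqref{visc} with $U=\Psi$, and we get
\begin{equation}\label{posit}
\liminf_{r\to0}\int_r^\infty\frac{F_1^u+F_2^u+F_3^u}{t^{1+\sigma}}\dd t\ge\eps(\Theta-u)(x^0)>0 .
\end{equation}
Moreover $F_j^u\le F_j^\Psi$, because $u-\Psi$ is minimal at $x^0$.

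\smallskip\noindent
{\bf Step 2: The case $a>e^{-p'}$.} Here $a^{2(p-1)}>e^{-2p}>e^{-4}$. By Lemma \ref{Lbar}, the integral in \eqref{posit} is negative, which is impossible.

\smallskip\noindent
{\bf Step 3: The case $a\le e^{-p'}$.} Now $1/\sigma<p'\le|\log a|$, and $a$ is as small as we wish if $\eps_0$ is small. Let $\bar x=(\frac a2,\frac a2,-b)$ and $g(t)=u(\bar x+t\be_1)$. By antisymmetry, $u(\bar x+t\be_2)=-g(t)$. We also have $u(x^0)\le a-M$ and $|u(x^0+y)-u(\bar x+y)|\le a$ for all $y$. With $\xi=2a-M$, it follows that for $t\in\R$,
\[
\sum_{j=1}^2J\big(u(x^0)-u(x^0+t\be_j)\big)\le J(|g(t)|+\xi)-J(|g(t)|-\xi)=:I(t).
\]
Put $\rho=a^{1/8}$. We claim that
\begin{equation}\label{canc}
\int_{|t|\ge\rho}\frac{I(t)}{|t|^{1+\sigma}}\dd t\le Cp'a^{1/4}.
\end{equation}
This is clear if $\xi\le0$, so let $M<2a$. The inequality $u\ge\Psi-M$, antisymmetry and \eqref{ps1} give $|u|\ge|\Theta|/p'-2a$ everywhere. With $b_1=b+\frac a2\ge\frac34$, we have
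\[
|\Theta(\bar x+t\be_1)|=\min\{|t|,|t+b_1|,b_1\}.
\]
Hence $|g(t)|-\xi\ge\sqrt a$ outside a set of measure at most $20p'\sqrt a$. For such $t$, the mean value theorem gives $I(t)\le4\sqrt a$. For the remaining $t$, Lemma \ref{Lel} gives $I(t)\le2$. The integral in \eqref{canc} is thus at most $8\sqrt a\,\rho^{-\sigma}/\sigma+40p'\sqrt a\,\rho^{-2}$, and the claim follows.

For $t<\rho$, we use $F_1^u+F_2^u\le Ct^p$. Together with \eqref{canc} and Lemma \ref{Lbar}, this shows that for $r<\rho$, the integral in \eqref{posit} is at most
\[
C\rho^{1/2}+Cp'a^{1/4}-\frac{a^{2(p-1)}}{2\sigma}\le\Big(C-\frac1{2\sigma}\Big)a^{1/16}<0,
\]
provided that $\eps_0$ is small. This contradicts \eqref{posit} again.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T3}(ii)]
Let $\eps\to0$ in Lemma \ref{Lex}. A subsequence converges locally uniformly to some $u\in\mathcal A$ with $\cL u=0$ in $\R^3$. By Proposition \ref{Plow} and \eqref{ps1}, $u\ge\Theta/p'$ in $\Sigma$. In particular, $u(t,0,-t)\ge t/p'$ for $t>0$. On the other hand, $u$ vanishes on the three planes $\{x_i=x_j\}$, so its differential at $0$ could only be zero. Hence $u$ is not differentiable at $0$.

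Finally, by \eqref{up}, $|u|<3$ on every line which is parallel to an axis and meets $B_2$. Truncating $u$ at the levels $\pm3$ therefore changes neither $u$ nor $\cL u$ in $B_2$.
\end{proof}

\end{document}
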